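\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bfL}{\mathbf L}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calU}{\mathcal U}
\newcommand{\calX}{\mathcal X}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
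\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quantized blow-up manifolds for CM--DNLS]{Quantized blow-up manifolds and rotational instability for Calogero--Moser derivative nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B44 (primary), 35Q55, 37K10}
\keywords{Calogero--Moser derivative nonlinear Schr\"odinger equation, quantized blow-up, blow-up manifold, rotational instability.}

\begin{abstract}
Jeong and Kim constructed smooth radial solutions to the gauge transformed Calogero--Moser derivative nonlinear Schr\"odinger equation which blow up at the \emph{quantized rates} $(T-t)^{2L}$. They also described, at a formal level, the dynamics near these solutions.

We determine the dynamics near \emph{every} smooth quantized blow-up solution, with no assumption on symmetry, chirality, mass, spatial decay, or the number of bubbles. The data producing $N$ bubbles with rates $(T-t)^{2L_1},\dots,(T-t)^{2L_N}$ form, locally in the data and the blow-up time, a smooth manifold of codimension exactly $2(L_1+\dots+L_N)-1$. This manifold contains chiral data of every mass above $2\pi N$. For all nearby data, the scale and the phase of each bubble are governed by a complex polynomial in time, whose coefficients are independent functions of the data. In particular, we prove the conjectured \emph{rotational instability}.

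The proof represents the solution through a Friedrichs model, in which the modulation parameters remain smooth across the blow-up time. The main step is a transversality property of these parameters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Calogero--Moser derivative nonlinear Schr\"odinger equation
\begin{equation}\label{CM}\tag{CM-DNLS}
\begin{cases}
i\partial_tu+\partial_{xx}u+2D_+(|u|^2)u=0,\quad (t,x)\in\R\times\R,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $D=-i\partial_x$, $D_+=D\Pi$, and $\Pi$ is the Fourier multiplier with symbol $\mathbf 1_{\xi>0}$. We take $u_0\in H^\infty=\bigcap_kH^k(\R)$ and denote the forward lifespan by $T(u_0)$. Our aim is to describe the set of data that blow up at quantized rates, and the flow in a full neighborhood of this set.

The equation was derived in \cite{ABW} from the classical Calogero--Moser system. It conserves the mass $M(u)=\int|u|^2$, and it is invariant under the $L^2$-scaling and the Galilean transforms $u\mapsto e^{i\nu x-i\nu^2t}u(t,x-2\nu t)$. The flow preserves the class $H^\infty_+=\Pi H^\infty$ of \emph{chiral} functions. G\'erard and Lenzmann \cite{GL} found a Lax pair, which we write as in \cite{KLV}:
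\begin{equation}\label{eq:pair}
\calL_u=D-u\Pi\bar u,\qquad \calP_u=i\partial_{xx}+2iuD_+\bar u.
\end{equation}
They also identified the ground state
\[
\calR(x)=\frac{\sqrt2}{x+i},\qquad M(\calR)=2\pi,
\]
and proved global existence for chiral $H^1$ data with mass at most $2\pi$. An explicit formula for chiral solutions is due to Killip, Laurens, and Vi\c{s}an \cite{KLV}.

We recall what is known about blow-up. K.~Kim, T.~Kim, and Kwon \cite{KKK} constructed smooth chiral solutions which concentrate $\calR$ at the scale $\lambda(t)\sim(T-t)^2$. Jeong and T.~Kim \cite{JK} obtained all the rates $(T-t)^{2L}$ for non-chiral data; see below. Soliton resolution was established in \cite{KK}. By the classification in \cite{JKKK}, a smooth single-bubble blow-up either has one of these rates or is faster than any power of $T-t$. On the torus, Chen and Lenzmann \cite{CL} used the explicit formula to classify blow-up for finite-gap data. They constructed one- and multi-bubble examples with the first rate and showed that these examples are unstable. They also announced rational blow-up data on the line.

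\subsection*{Gauge transform}
Set $\calG(u)=u\exp(-\frac i2\int_{-\infty}^x|u|^2)$. Then $v=-\calG(u)$ solves
\begin{equation}\label{GCM}\tag{$\calG$-CM}
i\partial_tv+\partial_{xx}v+|D|(|v|^2)v-\tfrac14|v|^4v=0,
\end{equation}
and $Q=-\calG(\calR)=\sqrt2(1+x^2)^{-1/2}$. This equation is invariant under reflection. We write $H^\infty_\rad$ for the set of $u\in H^\infty$ such that $\calG(u)$ is even, and we identify it through $\calG$ with the space of even functions in $H^\infty$.

The main theorem of \cite{JK} states that for every $L\ge1$ there is an even $v_0\in H^\infty$, with mass arbitrarily close to $2\pi$, such that
\begin{equation}\label{eq:JK}
v(t)-\frac{e^{i\gamma^*}}{\sqrt{\ell(T-t)^{2L}}}\,Q\Big(\frac{\cdot}{\ell(T-t)^{2L}}\Big)\to v^*\quad\text{in }L^2\quad\text{as }t\to T,
\end{equation}
with $\ell>0$, $\gamma^*\in\R$, and $v^*\in H^1$. The data are selected by a topological argument in $2L-1$ unstable directions. From the formal modulation equations, it is predicted there that $\lambda^{1/2}e^{-i\gamma}$ behaves like a complex polynomial in $t$ for nearby solutions, where $\gamma$ is the phase of the soliton.

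To state our results, let $\bfL=(L_1,\dots,L_N)$ be a tuple of positive integers and $|\bfL|=\sum L_n$. We say that $u_0\in H^\infty$ has \emph{type} $\bfL$ if $T=T(u_0)<\infty$ and
\begin{equation}\label{eq:type}
u(t)-\sum_{n=1}^N\frac{e^{i\gamma_n^*}}{\sqrt{\ell_n(T-t)^{2L_n}}}\,\calR\Big(\frac{\cdot-z_n(t)}{\ell_n(T-t)^{2L_n}}\Big)\to u^*\quad\text{in }L^2\quad\text{as }t\to T
\end{equation}
for some $\ell_n>0$, $\gamma_n^*\in\R$, $u^*\in L^2$, and real $z_n(t)\to x_n$ with $x_1<\dots<x_N$. Denote by $\calB_\bfL$ the set of data of type $\bfL$. Throughout,
\[
\calX=H^\infty,\qquad\calX=H^\infty_+,\qquad\text{or, when }N=1,\qquad\calX=H^\infty_\rad .
\]
Smoothness on these spaces is defined in Section~\ref{sec:notation}.

\begin{thm}[Quantized blow-up manifolds]\label{thm:main}
For every $\bfL$, the following hold.
\begin{enumerate}
\item (Manifold) For every $u_*\in\calB_\bfL\cap\calX$, there exist $\delta>0$ and a neighborhood $\calU$ of $u_*$ in $\calX$ such that
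\[
\{u_0\in\calU\cap\calB_\bfL:\ |T(u_0)-T(u_*)|<\delta\}
\]
is a smooth submanifold of $\calX$ of real codimension $2|\bfL|-1$. The blow-up time is smooth on it.
\item (Existence) The set $\calB_\bfL\cap\calX$ contains data of mass $m$ if and only if $m>2\pi N$.
\item (Asymptotic profile) In \eqref{eq:type}, we always have $u^*\in H^\infty$. For every $L\ge1$ and $m>2\pi$, there is an even $v_0\in H^\infty$ of mass $m$ for which \eqref{eq:JK} holds, with $v^*\in H^s$ if and only if $s<2L-\frac12$.
\end{enumerate}
\end{thm}

The first part follows from a description of all nearby solutions. For $a=\sqrt\lambda e^{i\gamma}\in\C\setminus\{0\}$ and $z\in\R$, write
\[
\calR_{a,z}(x)=\frac{e^{i\gamma}}{\sqrt\lambda}\calR\Big(\frac{x-z}\lambda\Big)=\frac{\sqrt2\,a}{x-z+i|a|^2}.
\]
We define $Q_{a,z}$ by the same modulation of $Q$, and we set $\calR_{0,z}=0$.

\begin{thm}[Normal form]\label{thm:normal}
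Let $u_*\in\calB_\bfL\cap\calX$ and $T_*=T(u_*)$. There exist an interval $I=(T_*-\delta,T_*+\delta)$, a neighborhood $\calU$ of $u_*$ in $\calX$, and a smooth submersion
\[
c=(c_{n,j})_{1\le n\le N,\,0\le j<L_n}:\calU\to\C^{|\bfL|},\qquad c(u_*)=0,
\]
with the following properties. For $u_0\in\calU$, set
\[
P_n(t)=(t-T_*)^{L_n}+\sum_{j<L_n}c_{n,j}(u_0)(t-T_*)^j .
\]
\begin{enumerate}
\item (Lifespan) If no $P_n$ has a real root, then $T(u_0)\ge T_*+\delta$. Otherwise, $T(u_0)$ is the smallest real root of $P_1\cdots P_N$, and it lies in $I$.
\item (Decomposition) There are smooth maps $q_n:I\times\calU\to\C\setminus\{0\}$ and $z_n:I\times\calU\to\R$, and a continuous map $r:I\times\calU\to L^2$, such that
\begin{equation}\label{eq:decomp}
u(t)=\sum_{n=1}^N\calR_{a_n,z_n}+r(t,u_0)\qquad\text{for }t\in I,\ t<T(u_0),
\end{equation}
where $a_n=\sqrt{\lambda_n}e^{i\gamma_n}=q_n(t,u_0)P_n(t)$.
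\end{enumerate}
\end{thm}

\begin{cor}[Rotational instability]\label{cor:rot}
The data for which no $P_n$ has a real root form an open dense subset of $\calU$. For such data, let $k_n$ be the number of roots of $P_n$ in the upper half-plane, counted with multiplicity. Then, for fixed $0<\eta<\delta/2$ and as $u_0\to u_*$,
\[
\gamma_n(T_*+\eta)-\gamma_n(T_*-\eta)=(2k_n-L_n)\pi+O(\eta)+o(1),\qquad\lambda_n(T_*\pm\eta)\sim\eta^{2L_n}.
\]
Every choice of $k_n\in\{0,\dots,L_n\}$, $1\le n\le N$, occurs arbitrarily close to $u_*$.
\end{cor}

\subsection*{Comments on Theorems \ref{thm:main} and \ref{thm:normal}}

\

\emph{1. Method and novelties.} We do not use a bootstrap argument. We construct modulation parameters which are smooth functions of $(t,u_0)$ across the blow-up time, and we prove that their Taylor coefficients in time can be varied independently (Proposition~\ref{prop:trans}). This transversality is the main new point. It holds at every smooth blow-up solution.

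Several ingredients come from earlier work. Our representation formula is a non-chiral relative of the explicit formula in \cite{KLV}. Detecting blow-up through eigenvalues, and the virial argument of Lemma~\ref{lem:virial}, have counterparts on the torus in \cite{CL}; see also \cite{GP}. The stationary theory that we use is that of the Friedrichs--Faddeev model \cite[Chapter 4]{Yafaev}. For the scattering theory of $\calL_u$ itself, see \cite{FR}.

\emph{2. Finite codimensional stability.} The sets of blow-up data in \cite{KKK,JK} are obtained by shooting, near one soliton, and their regularity is not addressed. Theorem~\ref{thm:main} shows that the count $2L-1$ in \cite{JK} is the exact codimension, and that dropping the symmetry creates no further instability.

The restriction on $T(u_0)$ in Theorem~\ref{thm:main} cannot be removed. Take $\bfL=(2)$ in Theorem~\ref{thm:normal} and a datum for which $P_1$ has two distinct real roots. Near this datum, $\calB_{(1)}$ contains two transversal hypersurfaces, one for each root.

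\emph{3. Rotational instability.} This phenomenon was predicted for \eqref{CM} in \cite{KKK} for $L=1$ and in \cite[Section 3.2]{JK} for all $L$. For other models, see \cite{BW,MRR,KimKwon}. Theorem~\ref{thm:normal} proves the formal polynomial law of \cite{JK}, up to the smooth factor $q_n$. When $L=1$, the manifold locally separates the solutions which turn by $\pi$ from those which turn by $-\pi$. For general $L$, the imaginary parts of the roots give $L$ rotational instabilities. Splitting the roots along the real axis gives $L-1$ further directions, which lead to slower quantized rates.

\emph{4. Chirality, mass, and asymptotic profile.} Chiral solutions with $L\ge2$ are left open in \cite{JK,JKKK}. Here they follow from transversality, which implies that every dense subspace of $H^\infty$ contains data of every type and every admissible mass. In particular, the data can be taken in $C_c^\infty$, or in the chiral Schwartz class. The regularity $v^*\in H^{2L-\frac12-}$ in Theorem~\ref{thm:main}(3) is the one expected in \cite{JK}. No result of \cite{JK} is used in the proofs.

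\emph{5. Scope.} We work in $H^\infty$ and do not determine the least Sobolev regularity at which the manifolds exist. We also make no claim about the solutions of Corollary~\ref{cor:rot} after time $T_*+\delta$.

\subsection*{Strategy of the proof}
Let $X$ be the position operator. By the Lax structure, $|u(t,x)|^2dx$ is the spectral measure of $u_0$ for $X+2t\calL_{u_0}$. Conjugating by $e^{-it\calL_{u_0}^2}$ turns this operator into $X+K(t)$. The operator $K(t)$ is smoothing, is defined for all $t$, and is smooth in $(t,u_0)$. No spatial decay is needed for this. Blow-up occurs exactly when $X+K(t)$ acquires an eigenvalue.

Near such an eigenvalue, a rank-one reduction gives
\[
u=\text{smooth}+\frac{\alpha\beta}{F},\qquad\Im F=-\pi|\alpha|^2,\qquad\partial_x\Re F\approx-1,\qquad\beta\approx\sqrt{2\pi},
\]
with $\alpha,\beta,F$ smooth in $(t,x,u_0)$. The singular term is a soliton whose parameter $a$ is essentially $\alpha$. Hence the rate is the order of vanishing of a smooth complex function of $t$.

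To vary $\partial_t^ja(T_*)$, we add to $u_*$ a wave packet of frequency $\xi\gg1$ which focuses at one blow-up point at time $T_*$. The response is of order $\xi^{2j-1}$ times the amplitude, so different $j$ and different bubbles decouple. The Malgrange division theorem then yields the polynomials $P_n$. Finally, we produce one solution of each type by prescribing the operators at the blow-up time.

\subsection*{Organization of the paper}
Section~\ref{sec:notation} contains the notation and the quoted results. In Section~\ref{sec:formula}, we prove the representation formula. In Section~\ref{sec:dynamics}, we construct the modulation parameters and reduce the main results to Propositions~\ref{prop:trans} and \ref{prop:exist}. These are proved in Sections~\ref{sec:trans} and \ref{sec:construct}.

\section{Notation and preliminaries}\label{sec:notation}

We write $\ip fg=\int f\bar g$, also for the duality between Sobolev spaces, and $\|\cdot\|$ for the $L^2$ norm. We set $(f\otimes g)h=\ip hgf$ and $(f\Pi\bar g)h=f\,\Pi(\bar gh)$. Let $X$ be the multiplication by the space variable, and let
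\[
\calD=\{f\in H^\infty:Xf\in H^\infty\}.
\]
An operator is called \emph{smoothing} if it is self-adjoint on $L^2$ and compact from $H^{-k}$ to $H^k$ for every $k$.

A map from an open subset of $\R^d\times H^\infty$ to a Banach space is \emph{smooth} if, for every $k$ and near every point, it is the restriction of a $C^k$ map on an open subset of $\R^d\times H^s$ for some $s$. A map into $H^\infty$ is smooth if it is smooth into each $H^k$. For instance, $\calG$ and $\calG^{-1}$ are smooth. The chain rule, and the implicit function theorem with finitely many unknowns, follow from their Banach space versions. A smooth map into $\R^d$ is a \emph{submersion} if its differential is onto. It is then open and has smooth local right inverses. A \emph{submanifold of codimension $d$} is a set which is locally a level set of such a map.

\begin{prop}[Local theory and Lax equation, \cite{dMP,GL,KKK}]\label{prop:local}
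For $u_0\in H^\infty$, \eqref{CM} has a unique maximal solution, which is smooth in time with values in $H^\infty$. The quantities $\|u\|$ and $\|\calL_uu\|$ are conserved, and
\[
\partial_tu=\calP_uu,\qquad\partial_t\calL_u=[\calP_u,\calL_u].
\]
If $T(u_0)<\infty$, then $\|u(t)\|_{H^1}\to\infty$ as $t\to T(u_0)$.
\end{prop}

Here the operators act on $L^2(\R)$, and chirality is not required \cite{KKK}. Since $\|Du\|\le\|\calL_uu\|+\|u\|_{L^\infty}^2\|u\|$, a finite-time blow-up solution is unbounded in $L^\infty$.

We record some identities. For $f,g,u\in H^\infty$, the formula $[X,\Pi]h=\frac i{2\pi}\int h$ gives
\begin{equation}\label{eq:comm}
[X,f\Pi\bar g]=\frac i{2\pi}f\otimes g,\qquad[X,\calL_u]=i-\frac i{2\pi}u\otimes u\qquad\text{on }\calD.
\end{equation}
For $u\in L^2\cap L^\infty$, Fourier inversion gives, in the weak sense,
\begin{equation}\label{eq:integral}
u\Pi\bar u=\frac1{2\pi}\int_0^\infty e^{i\sigma X}u\otimes e^{i\sigma X}u\,d\sigma.
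\end{equation}
Next, let $p=\Pi(|u|^2)$, so that $|u|^2=p+\bar p$. As operators, $\Pi|u|^2\Pi=p\Pi+\Pi\bar p$. Expanding $\calL_u^2$ with this identity, we obtain
\begin{equation}\label{eq:B}
\calP_u=B_u-i\calL_u^2,\qquad B_u\coloneqq-i\big((\calL_uu)\Pi\bar u+u\Pi\,\overline{\calL_uu}\big).
\end{equation}
The operator $B_u$ is skew-adjoint and bounded on every $H^k$.

Finally, we use the Malgrange--Mather division theorem in the following form.

\begin{lem}[{\cite[Section 7.5]{Hor}}]\label{lem:division}
Let $L\ge1$, let $\Omega$ be a small ball about $0$ in $\C^L$, and set $P_c(\tau)=\tau^L+\sum_{j<L}c_j\tau^j$. There are continuous linear maps $f\mapsto\mathsf q_f\in C^\infty(\R\times\Omega)$ and $f\mapsto\varrho_{j,f}\in C^\infty(\Omega)$ on the Schwartz space such that
\[
f(\tau)=\mathsf q_f(\tau,c)P_c(\tau)+\sum_{j<L}\varrho_{j,f}(c)\tau^j,\qquad\tau\in\R,\ c\in\Omega.
\]
\end{lem}

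\section{Representation formula}\label{sec:formula}

In this section, we express the solution through a smoothing perturbation of $X$. Let $u_0\in H^\infty$ and $\calL=\calL_{u_0}$. For all $t\in\R$, define
\begin{equation}\label{eq:K}
\begin{gathered}
E(t)=e^{-it\calL^2},\qquad\psi_l(t)=\calL^lE(t)u_0,\qquad\psi=\psi_0,\\
K(t)=\frac1{2\pi}\int_0^t(\psi_1\otimes\psi+\psi\otimes\psi_1)(\tau)\,d\tau,\qquad A(t)=X+K(t).
\end{gathered}
\end{equation}

\subsection{A Friedrichs model}
If $u_0\in H^s$ for an integer $s\ge1$, then $u_0\Pi\bar u_0$ is bounded on $H^k$ for $|k|\le s$. Hence
\begin{equation}\label{eq:domain}
\operatorname{Dom}(\calL^k)=H^k\qquad\text{for }0\le k\le s+1,
\end{equation}
with norms that are equivalent locally uniformly in $u_0$. It follows that $E(t)$ is bounded on $H^k$ for $|k|\le s$, uniformly in $t$. The operator $\calL^2$ is a real polynomial in $u_0$. By Duhamel's formula, $(t,u_0)\mapsto E(t)$ is therefore of class $C^m$ on $\R\times H^s$, as an operator from $H^{k+2m+2}$ to $H^k$, whenever $s\ge k+2m+2$.

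Thus $\psi_l$ is a smooth function of $(t,u_0)\in\R\times H^\infty$ with values in $H^\infty$. The operator $K(t)$ is smoothing, and it is smooth in $(t,u_0)$ as an operator from $H^{-k}$ to $H^k$.

\begin{lem}[Conjugation identity]\label{lem:conj}
We have $E(t)\calD=\calD$ and, on $\calD$,
\begin{equation}\label{eq:conj}
A(t)E(t)=E(t)(X+2t\calL),\qquad[A(t),\calL]=i-\frac i{2\pi}\psi(t)\otimes\psi(t).
\end{equation}
In particular, $A(t)$ is unitarily equivalent to the closure of $(X+2t\calL)|_\calD$.
\end{lem}

\begin{proof}
By \eqref{eq:integral},
\[
e^{-isX}\calL e^{isX}=\calL+s-\frac1{2\pi}\int_0^se^{-i\sigma X}u_0\otimes e^{-i\sigma X}u_0\,d\sigma.
\]
The perturbation of $\calL$ here is differentiable in $s$ in the operator norm of each $H^k$. Its derivative at $s=0$ is $C=1-\frac1{2\pi}u_0\otimes u_0$. By Duhamel's formula, $e^{-isX}E(t)e^{isX}f$ is differentiable in $L^2$ at $s=0$ for $f\in H^\infty$. If $f\in\calD$, it follows that $XE(t)f\in L^2$ and
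\[
[X,E(t)]f=\int_0^tE(t-\tau)(\calL C+C\calL)E(\tau)f\,d\tau=2tE(t)\calL f-K(t)E(t)f.
\]
This proves the invariance of $\calD$ and the first identity. The second follows from \eqref{eq:comm}. Lastly, $\calD$ is a core for $A(t)$.
\end{proof}

For $\Im z>0$, set $R(z)=(X-z)^{-1}$. Then
\begin{equation}\label{eq:R}
\ip{R(z)f}g=2\pi i\,\Pi(f\bar g)(z).
\end{equation}
Since $H^1$ is an algebra embedded in $C^{1/2}$, the function $R(z):H^1\to H^{-1}$ extends to $\Im z\ge0$ and is bounded and norm continuous there. For real $x$, the function $R(x):H^{k+1}\to H^{-k-1}$ is of class $C^k$ with bounded derivatives, and
\begin{equation}\label{eq:Im}
(X-x)R(x)f=f,\qquad\Im\ip{R(x)f}f=\pi|f(x)|^2.
\end{equation}
If $f\in H^\infty$ and $f(x)=0$, then $R(x)f=f/(X-x)\in\calD$.

\begin{lem}[Fredholm alternative]\label{lem:Fredholm}
Let $K$ be smoothing, $x\in\R$, and $k\ge1$. Then $1+KR(x)$ is invertible on $H^k$ if and only if $x$ is not an eigenvalue of $X+K$. All eigenfunctions belong to $\calD$. Moreover, $\|KR(x)\|_{H^k\to H^k}\to0$ as $|x|\to\infty$.
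\end{lem}

\begin{proof}
The operator $KR(x)$ is compact. If $f+KR(x)f=0$, then $f\in H^\infty$ and
\[
\pi|f(x)|^2=-\Im\ip{R(x)f}{KR(x)f}=0.
\]
Thus $R(x)f\in\calD$ is an eigenfunction if $f\ne0$. Conversely, let $e\in L^2$ be an eigenfunction. Then $f=(X-x)e=-Ke$ is in $H^\infty$ and vanishes at $x$. So $e=R(x)f$ and $f+KR(x)f=0$.

The last claim is clear for $K=g_1\otimes g_2$ with $g_1,g_2\in C_c^\infty$. It follows in general by approximation.
\end{proof}

\begin{lem}[Virial identity]\label{lem:virial}
Every eigenvalue of $A(t)$ is simple, and every eigenfunction satisfies $|\ip{\psi(t)}e|^2=2\pi\|e\|^2$. If $A(t)$ has $N\ge1$ eigenvalues, then $2\pi N<M(u_0)$.
\end{lem}

\begin{proof}
The identity is $\ip{[A(t),\calL]e}e=0$ combined with \eqref{eq:conj}. In particular, no eigenfunction is orthogonal to $\psi(t)$, which gives simplicity. Bessel's inequality gives $2\pi N\le M(u_0)$.

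If equality holds, then $\psi(t)$ lies in the span $V$ of the eigenfunctions. For an eigenfunction $e$ with eigenvalue $x$, \eqref{eq:conj} gives $(A(t)-x)\calL e\in V$, and hence $\calL e\in V$. So the finite-dimensional space $V$ is invariant under $A(t)-2t\calL=E(t)XE(t)^*$. This is impossible.
\end{proof}

\subsection{Formula for the solution}

\begin{prop}\label{prop:formula}
On the interval of existence, let $W(t)$ be the unitary solution of $\partial_tW=B_{u(t)}W$, $W(0)=1$. Then $W(t)$ preserves $H^\infty$ and $\calD$, and
\begin{equation}\label{eq:W}
W^*\calL_{u(t)}W=\calL,\qquad W^*u(t)=\psi(t),\qquad W^*XW=A(t).
\end{equation}
Moreover,
\begin{equation}\label{eq:formula}
u(t,x)=\big[(1+K(t)R(x))^{-1}\psi(t)\big](x),
\end{equation}
and $T(u_0)$ is the first positive time at which $A(t)$ has an eigenvalue, or $\infty$ if there is none.
\end{prop}

\begin{proof}
\textbf{Step 1.} By \eqref{eq:comm}, $B_u$ is bounded for each norm $\|f\|_{H^k}+\|Xf\|_{H^k}$, as well as on $H^k$. So $W$ and $W^*$ preserve $H^\infty$ and $\calD$. By Proposition~\ref{prop:local} and \eqref{eq:B},
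\[
\partial_t\calL_u=[B_u,\calL_u],\qquad\partial_tu=B_uu-i\calL_u^2u.
\]
These give the first two identities in \eqref{eq:W}. For the third, we use
\[
\partial_t(W^*XW)=W^*[X,B_u]W=\frac1{2\pi}(\psi_1\otimes\psi+\psi\otimes\psi_1).
\]
In particular, $A(t)$ has no eigenvalue on the interval of existence.

\textbf{Step 2.} We prove \eqref{eq:formula} and omit $t$ from the notation. As $s\to+\infty$, we have $e^{isX}\Pi e^{-isX}=\mathbf 1_{D>s}\to0$ strongly. Hence $B_ue^{-isX}\to0$ strongly. Since $W^*-1=-\int_0^tW^*B_u$, we also have $(W^*-1)e^{-isX}\to0$ strongly. Therefore
\[
\Omega(s)\coloneqq e^{isX}e^{-isA}\psi=e^{isX}W^*e^{-isX}u\to u\quad\text{in }L^2.
\]
Consider the Abel means
\[
\epsilon\int_0^\infty e^{-\epsilon s}\Omega(s)\,ds=\psi-i\int_0^\infty e^{-\epsilon s}e^{isX}Ke^{-isA}\psi\,ds.
\]
They converge to $u$ in $L^2$ as $\epsilon\to0$. Their value at $x$ is
\[
\big[\psi-K(A-x-i\epsilon)^{-1}\psi\big](x)=\big[(1+KR(x+i\epsilon))^{-1}\psi\big](x).
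\]
By Lemma~\ref{lem:Fredholm}, this converges to the right side of \eqref{eq:formula}, which is continuous in $x$.

\textbf{Step 3.} Suppose that $T=T(u_0)<\infty$ and that $A(T)$ has no eigenvalue. By Lemma~\ref{lem:Fredholm} and compactness, $(1+K(t)R(x))^{-1}$ is bounded on $H^1$ uniformly for $(t,x)\in[0,T]\times\R$. Then $u$ is bounded in $L^\infty$ by \eqref{eq:formula}, a contradiction.
\end{proof}

\section{Dynamics near a blow-up solution}\label{sec:dynamics}

Fix $u_*\in H^\infty$ with $T_*=T(u_*)<\infty$. Let $x_1<\dots<x_N$ be the eigenvalues of $A(T_*)$ for this datum. By Lemma~\ref{lem:virial}, we can choose eigenfunctions $e_n$ with
\[
\|e_n\|=1,\qquad\ip{\psi(T_*)}{e_n}=\sqrt{2\pi}.
\]

\subsection{Modulation parameters}
With $e_n$ kept fixed, set
\[
K_n(t,u_0)=K(t)+e_n\otimes e_n.
\]
At $(T_*,u_*)$, the number $x_n$ is not an eigenvalue of $X+K_n$. Indeed, pairing the eigenvalue equation with $e_n$ shows that an eigenfunction is orthogonal to $e_n$. It would then be a second eigenfunction of $A(T_*)$ at $x_n$. Hence $S_n=(1+K_nR(x))^{-1}$ exists for $(t,x,u_0)$ near $(T_*,x_n,u_*)$, and we define the smooth functions
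\begin{equation}\label{eq:def}
\begin{aligned}
\alpha_n&=(S_ne_n)(x),&F_n&=1-\ip{R(x)S_ne_n}{e_n},\\
u_n^{\rm reg}&=(S_n\psi)(x),&\beta_n&=\ip{R(x)S_n\psi}{e_n}.
\end{aligned}
\end{equation}

The equation $f+KR(x)f=\psi$ reads $f=S_n\psi+\ip{R(x)f}{e_n}S_ne_n$. Thus $1+KR(x)$ is invertible if and only if $F_n\ne0$. In that case, the right side of \eqref{eq:formula} equals
\begin{equation}\label{eq:Feshbach}
u_n^{\rm reg}+\frac{\alpha_n\beta_n}{F_n}.
\end{equation}
Writing $e_n=f+K_nR(x)f$ with $f=S_ne_n$ and using \eqref{eq:Im}, we get
\begin{equation}\label{eq:ImF}
\Im F_n=-\pi|\alpha_n|^2.
\end{equation}
At $(t,u_0)=(T_*,u_*)$, one checks that $S_ne_n=(X-x)e_n/(1+x_n-x)$. Hence
\begin{equation}\label{eq:base}
R(x)S_ne_n=\frac{e_n}{1+x_n-x},\qquad\alpha_n=0,\qquad F_n=\frac{x_n-x}{1+x_n-x}\qquad\text{at }(T_*,x,u_*).
\end{equation}
In particular, $\partial_xF_n=-1$ at $(T_*,x_n,u_*)$. We can therefore define smooth functions $z_n$, $\kappa_n$, and $\tilde a_n$ of $(t,u_0)$ by
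\begin{equation}\label{eq:atilde}
\Re F_n(t,z_n,u_0)=0,\qquad\kappa_n=-\partial_x\Re F_n(t,z_n,u_0),\qquad\tilde a_n=\alpha_n(t,z_n,u_0).
\end{equation}

\begin{prop}[Decomposition]\label{prop:decomp}
There exist $I=(T_*-\delta,T_*+\delta)$, a neighborhood $\calU$ of $u_*$ in $H^\infty$, disjoint intervals $J_n$ centered at $x_n$, and functions $a_n$ on $I\times\calU$, each equal to $\tilde a_n$ times a smooth nonvanishing function, such that the following hold for $u_0\in\calU$.
\begin{enumerate}
\item If some $a_n(\cdot,u_0)$ vanishes in $I$, then $T(u_0)$ is the first such zero. Otherwise $T(u_0)\ge T_*+\delta$.
\item The decomposition \eqref{eq:decomp} holds with a continuous map $r:I\times\calU\to L^2$, and $r(T_*,u_*)\in H^\infty$.
\item For $t\in I$ with $t<T(u_0)$, we have $\sup_{J_n}|u(t)|\sim|a_n(t,u_0)|^{-1}$.
\end{enumerate}
The number $\delta$ can be taken arbitrarily small.
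\end{prop}

\begin{proof}
\textbf{Step 1.} Choose $J_n$, $\delta$, and $\calU$ so small that $z_n\in J_n$ and $\partial_x\Re F_n\le-\frac12$ on $I\times J_n\times\calU$. By Lemma~\ref{lem:Fredholm} and continuity, we may assume that $(1+K(t)R(x))^{-1}$ is uniformly bounded on $H^1$ for $t\in I$ and $x\notin\bigcup J_n$. After shrinking $\calU$, the same holds for $0\le t\le T_*-\delta$ and all $x$. By \eqref{eq:ImF}, $F_n$ vanishes exactly when $x=z_n$ and $\tilde a_n=0$. So (1) follows from Proposition~\ref{prop:formula}.

\textbf{Step 2.} We drop the index $n$ and write $\tilde\beta=\beta(t,z,u_0)$. We claim that
\begin{equation}\label{eq:residue}
|\tilde\beta|^2=2\pi\kappa\qquad\text{whenever }\tilde a=0.
\end{equation}
In this case, $\tilde e=R(z)S(z)e$ belongs to $\calD$ and solves $(X+K_n-z)\tilde e=e$. Also $\ip{\tilde e}e=1$, because $F=0$ at $z$. Thus $\tilde e$ is an eigenfunction of $A(t)$.

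For $f\in H^\infty$ and $x\in J$, we have $(X+K_n-x)R(x)S(x)f=f$. Pairing with $\tilde e$ gives
\[
\ip f{\tilde e}=\ip{R(x)S(x)f}{e+(z-x)\tilde e}.
\]
Taking $f=\psi$ and $x=z$, we find $\tilde\beta=\ip\psi{\tilde e}$. Taking $f=e$, we find $F=(z-x)\ip{R(x)S(x)e}{\tilde e}$, so that $\kappa=\|\tilde e\|^2$. Now \eqref{eq:residue} follows from Lemma~\ref{lem:virial}.

In particular, $\tilde\beta\ne0$ near $(T_*,u_*)$. Define
\[
a=-\sqrt{\frac\pi\kappa}\,\frac{\tilde\beta}{|\tilde\beta|}\,\tilde a,\qquad\mu=\frac{|\tilde\beta|}{\sqrt{2\pi\kappa}},\qquad\tilde F=-\kappa(x-z)-i\pi|\tilde a|^2.
\]
Then $\tilde a\tilde\beta/\tilde F=\mu\calR_{a,z}(x)$, and $\mu=1$ wherever $a=0$.

\textbf{Step 3.} Let $x\in J$ and $y=x-z$. Since $\alpha=\tilde a+O(y)$, \eqref{eq:ImF} gives
\[
|F|\gtrsim|y|+|\tilde a|^2\sim|\tilde F|,\qquad|F-\tilde F|\lesssim y^2+|\tilde a||y|.
\]
Hence
\begin{equation}\label{eq:bounded}
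\Big|\frac{\alpha\beta}F-\mu\calR_{a,z}(x)\Big|\lesssim\frac{|y|}{|F|}+\frac{|\tilde a|(y^2+|\tilde a||y|)}{|F||\tilde F|}\lesssim1.
\end{equation}
This proves (3), after shrinking $\delta$ and $\calU$ so that $a$ is small.

Let $\tilde u$ be the right side of \eqref{eq:formula}, which is defined for all $(t,u_0)\in I\times\calU$ and all but finitely many $x$. Set $r=\tilde u-\sum\calR_{a_n,z_n}$ and write
\[
r=r_1+\sum_n(\mu_n-1)\calR_{a_n,z_n},\qquad r_1=\tilde u-\sum_n\mu_n\calR_{a_n,z_n}.
\]
The sum in the first formula is continuous in $L^2$, because $\|\calR_{a,z}\|^2\le2\pi$ and $\mu_n=1$ wherever $a_n=0$. The function $r_1$ is continuous in $(t,u_0)$ for each fixed $x\notin\{z_n\}$. It is bounded on $\bigcup J_n$ by \eqref{eq:bounded}. Outside $\bigcup J_n$, we have
\begin{equation}\label{eq:outer}
\tilde u(t,x)=\psi(t,x)-\frac1{2\pi}\int_0^t\big(\omega_0(\tau,x)\psi_1(\tau,x)+\omega_1(\tau,x)\psi(\tau,x)\big)d\tau,
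\end{equation}
where the functions $\omega_l(\tau,x)=\ip{R(x)(1+K(t)R(x))^{-1}\psi(t)}{\psi_l(\tau)}$ are bounded. Thus
\[
|r_1|\lesssim(1+|x|)^{-1}+|\psi(t,x)|+\int_0^t(|\psi|+|\psi_1|)(\tau,x)\,d\tau.
\]
The right side is continuous in $(t,u_0)$ with values in $L^2$. By dominated convergence, so is $r_1$.

Finally, take $(t,u_0)=(T_*,u_*)$. On $J_n$, we have $r=u_n^{\rm reg}$ by \eqref{eq:base}. Away from the points $x_n$, all $x$-derivatives of $\omega_l$ are bounded. So \eqref{eq:outer} gives $r\in H^\infty$.
\end{proof}

We note two consequences. First, if $\|\calR_{a,z}-\calR_{a',z'}\|\to0$, then $a'/a\to1$ and $(z'-z)/|a|^2\to0$. The same is true for $Q_{a,z}$. Comparing \eqref{eq:type} with \eqref{eq:decomp} near each concentration point, we obtain the following.
\begin{equation}\label{eq:criterion}
\parbox{0.85\textwidth}{A datum $u_0\in\calU$ with $T(u_0)\in I$ has type $\bfL'$ if and only if the nonzero orders of vanishing of $a_1(\cdot,u_0),\dots,a_N(\cdot,u_0)$ at $T(u_0)$ are, in this order, the entries of $\bfL'$.}
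\end{equation}
Second, suppose that $u=\calR_{a,z}+u^*+o_{L^2}(1)$ with $a\to0$ and $z\to0$. The cross term in $\int_{-\infty}^x|u|^2$ tends to zero uniformly, and the bubble contributes $2\pi\mathbf 1_{x>0}$ in the limit. Therefore
\begin{equation}\label{eq:gauged}
-\calG(u)=e^{-i\theta}Q_{a,z}+\sgn(x)\calG(u^*)+o_{L^2}(1),\qquad\theta=\frac12\int_{-\infty}^0|u^*|^2.
\end{equation}

We now state the two remaining ingredients and postpone their proofs.

\begin{prop}[Transversality]\label{prop:trans}
For every $k\ge0$, the map
\[
u_0\mapsto\Big(M(u_0),\ \big(\partial_t^j\tilde a_n(T_*,u_0)\big)_{1\le n\le N,\ 0\le j\le k}\Big)\in\R\times\C^{N(k+1)}
\]
has surjective differential at $u_*$. If $u_*$ is chiral, the same holds for its restriction to $H^\infty_+$.
\end{prop}

\begin{prop}[One solution of each type]\label{prop:exist}
For every $\bfL$ and $m>2\pi N$, there exists $u_0\in\calB_\bfL$ of mass $m$ whose asymptotic profile vanishes at $x_n$ to order exactly $2L_n-1$. If $N=1$, we can take $u_0\in H^\infty_\rad$.
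\end{prop}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:normal} assuming Proposition~\ref{prop:trans}]
\textbf{Step 1.} By \eqref{eq:criterion}, $\tilde a_n(\cdot,u_*)$ vanishes to order $L_n$ at $T_*$. Apply Lemma~\ref{lem:division} with $L=L_n$ to
\[
f(\tau)=\chi(\tau)\tilde a_n(T_*+\tau,u_0),
\]
where $\chi$ is a cut-off equal to $1$ near $0$. The functions $\mathsf q$ and $\varrho_j$ are then smooth in $(\tau,c,u_0)$. At $(c,u_0)=(0,u_*)$, we have $\varrho_j=0$ and $\mathsf q|_{\tau=0}\ne0$. Differentiating the division identity at this point gives
\begin{equation}\label{eq:mod}
df\equiv\mathsf q\sum_{j<L_n}dc_j\,\tau^j+\sum_{j<L_n}d\varrho_j\,\tau^j\pmod{\tau^{L_n}}.
\end{equation}
Thus $\partial_c\varrho$ is invertible, and we can solve $\varrho=0$ for $c=(c_{n,j}(u_0))_j$. After shrinking $\delta$ and then $\calU$, we have $a_n=q_nP_n$ with $q_n\ne0$, and all roots of $P_n$ lie within $\delta/2$ of $T_*$. Statements (1) and (2) now follow from Proposition~\ref{prop:decomp}.

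By \eqref{eq:mod}, $dc(u_*)$ is obtained from the differentials of $\partial_t^j\tilde a_n(T_*,\cdot)$, $j<L_n$, by an invertible linear map. Proposition~\ref{prop:trans} therefore shows that
\begin{equation}\label{eq:submersion}
(M,c)\text{ is a submersion near }u_*\text{ on }H^\infty,\text{ and on }H^\infty_+\text{ if }u_*\in H^\infty_+.
\end{equation}

\textbf{Step 2.} It remains to show that $c$ is a submersion on $H^\infty_\rad$ when $u_*\in H^\infty_\rad$ and $\bfL=(L)$. In this case $x_1=0$. Let $\iota$ be the smooth involution of $H^\infty$ obtained by conjugating the reflection with $\calG$. It commutes with the flow and fixes $u_*$.

Apply \eqref{eq:decomp} and \eqref{eq:gauged} to $u_0$ and to $\iota u_0$. The two gauge transformed solutions are reflections of each other. Hence
\[
a_1(t,\iota u_0)/a_1(t,u_0)\to1\qquad\text{as }(t,u_0)\to(T_*,u_*),\quad t<T(u_0).
\]
The restriction $t<T(u_0)$ is void on $I$ when $P_1$ has no real root. Such data are dense by \eqref{eq:submersion}. By continuity, in the notation of Lemma~\ref{lem:division},
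\begin{equation}\label{eq:reflect}
|P_{c(\iota u_0)}(\tau)-P_{c(u_0)}(\tau)|\le o(1)\,|P_{c(u_0)}(\tau)|\qquad\text{as }(\tau,u_0)\to(0,u_*).
\end{equation}

Let $\sigma$ be a smooth right inverse of $c$ with values in $H^\infty$ and $\sigma(0)=u_*$, and set $\Theta=c\circ\iota\circ\sigma$. Take $c\in\C^L$ whose only nonzero entry is $c_j=\omega\eta^{L-j}$, with $|\omega|=1$ and $\eta\to0^+$. On $|\tau|\le\eta$, we have $|P_c|\le2\eta^L$. So \eqref{eq:reflect} gives $\Theta_l(c)-c_l=o(\eta^{L-l})$, which is $o(|c|)$ for $l\le j$. Hence $d\Theta(0)-1$ is strictly triangular, and $1+d\Theta(0)$ is invertible.

For $h=d\sigma(0)c'$, the vector $h+d\iota(u_*)h$ is tangent to $H^\infty_\rad$. Its image under $dc(u_*)$ is $(1+d\Theta(0))c'$. This proves surjectivity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rot}]
The map $c$ is continuous and open, which gives the first and last claims. A root $T_*+\zeta$ with $\zeta\to0$ and $\Im\zeta\ne0$ changes the argument of $P_n$ on $[T_*-\eta,T_*+\eta]$ by $\pi\sgn(\Im\zeta)+o(1)$. The argument of $q_n$ changes by $O(\eta)$. Also $|P_n(T_*\pm\eta)|\to\eta^{L_n}$.
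\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:trans} and \ref{prop:exist}]
(1) By \eqref{eq:criterion}, a datum $u_0\in\calU$ with $T(u_0)\in I$ has type $\bfL$ if and only if $P_n(t)=(t-T)^{L_n}$ for all $n$, with a common real $T$. In that case
\[
T=T(u_0)=T_*-c_{1,L_1-1}(u_0)/L_1.
\]
These tuples of polynomials form an embedded real curve in $\C^{|\bfL|}$. Its preimage under the submersion $c$ has codimension $2|\bfL|-1$.

(2) Necessity follows from Lemma~\ref{lem:virial} and \eqref{eq:criterion}. For $H^\infty$ and $H^\infty_\rad$, sufficiency is Proposition~\ref{prop:exist}.

For $H^\infty_+$, take $u_*\in\calB_\bfL$ of mass $m$, and let $\mathcal Y$ be any dense subspace of $H^\infty$. By \eqref{eq:submersion}, there is a finite-dimensional subspace $V\subset\mathcal Y$, over $\R$, on which $d(M,c)(u_*)$ is bijective. For $u'\in\mathcal Y$ near $u_*$, the implicit function theorem gives a small $h\in V$ with $(M,c)(u'+h)=(m,0)$. Thus $u_0=u'+h\in\mathcal Y$ has type $\bfL$ and mass $m$.

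Choose $\mathcal Y=\{f:\hat f\in C_c^\infty\}$. Then $e^{i\nu x}u_0$ is a chiral Schwartz function for large $\nu$. By Galilean invariance, it has the same type and mass as $u_0$.

(3) The first claim is contained in Proposition~\ref{prop:decomp}(2). For the second, take the radial solution of Proposition~\ref{prop:exist} and use \eqref{eq:gauged}. Evenness gives $\|Q_{a,z}-Q_{a,-z}\|\to0$, so $z=o(|a|^2)$. Hence \eqref{eq:JK} holds with $v^*=\sgn(x)\calG(u^*)$. The function $\calG(u^*)\in H^\infty$ vanishes at $0$ to order exactly $2L-1$. So $\partial_x^{2L-1}v^*$ has a nonzero jump at $0$ and is $H^\infty$ on both half-lines. Therefore $v^*\in H^s$ if and only if $s<2L-\frac12$.
\end{proof}

\section{Transversality}\label{sec:trans}

In this section, we prove Proposition~\ref{prop:trans}. All quantities are evaluated at $u_0=u_*$, and we write $E_*=E(T_*)$ and $A=A(T_*)$. A dot denotes the derivative with respect to $u_0$ in a direction $h\in H^\infty$. Implicit constants do not depend on $h$. We have
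\begin{equation}\label{eq:Ldot}
\dot\calL f=-h\Pi(\bar u_*f)-u_*\Pi(\bar hf),\qquad\|\dot\calL f\|_{H^k}\lesssim\|h\|_{H^k}\|f\|_{H^{k+1}}\quad(k\ge0).
\end{equation}

\begin{lem}[Linearized estimates]\label{lem:lin}
For $j,k,l\ge0$ and bounded $t$, we have
\begin{align}
\|\dot\psi_l(t)-D^lE(t)h\|_{H^{k+1}}&\lesssim\|h\|_{H^{k+l}},\label{eq:psidot}\\
\|\partial_t^j\dot K(t)\|_{H^{-k-1}\to H^{k+1}}&\lesssim\|h\|_{H^{k+2j}}.\label{eq:Kdot}
\end{align}
\end{lem}

\begin{proof}
\textbf{Step 1.} We have $i\partial_t\dot\psi=\calL^2\dot\psi+g$, where $g=\calL\dot\calL\psi+\dot\calL\psi_1$ is bounded in $C^1_tH^{k-1}$ by $\|h\|_{H^k}$. Hence
\[
\Delta\coloneqq\dot\psi-E(t)h=-i\int_0^tE(t-\tau)g(\tau)\,d\tau,\qquad\calL^2\Delta=-\int_0^t\big(\partial_\tau E(t-\tau)\big)g(\tau)\,d\tau.
\]
After an integration by parts, both are bounded in $H^{k-1}$ by $\|h\|_{H^k}$. This gives \eqref{eq:psidot} for $l=0$. For $l\ge1$, we use
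\[
\dot\psi_l=\calL^l\dot\psi+\sum_{p<l}\calL^p\dot\calL\psi_{l-1-p}
\]
and the fact that $\calL^l-D^l$ has order $l-1$. In particular, $\|\dot\psi_l\|_{H^k}\lesssim\|h\|_{H^{k+l}}$.

\textbf{Step 2.} Since $\partial_t\psi_l=-i\psi_{l+2}$, for $j\ge1$ we have
\begin{equation}\label{eq:Kj}
\partial_t^jK=\frac{(-i)^{j-1}}{2\pi}\psi_{2j-1}\otimes\psi+\sum_{l=0}^{2j-2}C_{j,l}\,\psi_l\otimes\psi_{2j-1-l}
\end{equation}
with constants $C_{j,l}$. So \eqref{eq:Kdot} for $j\ge1$ follows from Step 1.

For $j=0$, we gain regularity from the time integral. Up to adjoints, it suffices to estimate
\[
Y_l=\int_0^t\dot\psi_l\otimes f\,d\tau,\qquad l\in\{0,1\},\quad f\in\{\psi,\psi_1\}.
\]
We regard these as operators on $H^{-k-1}$. They map into $H^{k-1}$ with norm $O(\|h\|_{H^k})$. By ellipticity, it is enough to show that $\calL Y_l$ maps into $H^k$ with the same bound. For $l=1$, insert $\calL\dot\psi_1=i\partial_t\dot\psi-\dot\calL\psi_1$ and integrate by parts in time. For $l=0$, use $\calL Y_0=Y_1-\int_0^t\dot\calL\psi\otimes f\,d\tau$.
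\end{proof}

Define the bounded functional $\Phi_n$ on $H^1$ by
\[
\Phi_n(f)=(S_nf)(x_n),\qquad\text{with $S_n$ evaluated at }(T_*,x_n,u_*).
\]
Fix a Schwartz function $g$ with $\operatorname{supp}\hat g\subset[1,2]$ and $g(0)=1$. For $\xi\ge1$, set
\[
g_{m,\xi}(x)=g(\xi(x-x_m)).
\]

\begin{lem}\label{lem:Phi}
The following hold.
\begin{enumerate}
\item $\Phi_n((A-x_n)f)=0$ for $f\in\calD$.
\item $|\Phi_n(f)|^2\lesssim\|f\|\,\|f\|_{H^1}$.
\item $\Phi_n(g_{m,\xi})\to s_n\delta_{mn}$ as $\xi\to\infty$, where $|s_n|=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $S_n(X+K_n-x_n)f=(X-x_n)f$, which vanishes at $x_n$. Also $\Phi_n(e_n)=0$ by \eqref{eq:base}. This proves (1).

Write $\Phi_n=\ip\cdot{\phi_n}$ with $\phi_n\in H^{-1}$, and set $\zeta_n=K_n\phi_n\in H^\infty$. From $S_n=1-S_nK_nR(x_n)$ and \eqref{eq:R}, we get
\[
\Phi_n(f)=f(x_n)-\ip{R(x_n)f}{\zeta_n}=f(x_n)-2\pi i\,\Pi(f\bar\zeta_n)(x_n).
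\]
This gives (2). Moreover, $(1-\Pi)(g_{m,\xi}\bar\zeta_n)\to0$ uniformly, since its Fourier transform has $L^1$ norm $O(\int_{|\eta|\ge\xi}|\hat\zeta_n|)$. Hence the limit in (3) holds with $s_n=1-2\pi i\,\overline{\zeta_n(x_n)}$.

The number $\Phi_n(\zeta_n)=\ip{K_n\phi_n}{\phi_n}$ is real. By \eqref{eq:Im}, this means that $\Im\zeta_n(x_n)=\pi|\zeta_n(x_n)|^2$, which is equivalent to $|s_n|=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trans}]
Write $\Lambda_{n,j}(h)=\partial_t^j\dot{\tilde a}_n(T_*)$.

\textbf{Step 1.} We identify the leading part of $\Lambda_{n,j}$. By \eqref{eq:def},
\[
\dot\alpha_n=-(S_n\dot KR(x)S_ne_n)(x),\qquad\dot F_n=\ip{R(x)S_n\dot KR(x)S_ne_n}{e_n}.
\]
The operators $S_n:H^{k+1}\to H^{k+1}$ and $R(x):H^{k+1}\to H^{-k-1}$, and the evaluation at $x$ on $H^{k+1}$, are $C^k$ in $x$. Time derivatives of $S_n$ cost no regularity. So \eqref{eq:Kdot} gives
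\[
|\partial_t^j\partial_x^k\dot\alpha_n|+|\partial_t^j\partial_x^k\dot F_n|\lesssim\|h\|_{H^{2j+k}}.
\]
By \eqref{eq:atilde},
\[
\dot z_n=\kappa_n^{-1}\Re\dot F_n(t,z_n),\qquad\dot{\tilde a}_n=\dot\alpha_n(t,z_n)+\partial_x\alpha_n(t,z_n)\dot z_n.
\]
Consequently,
\begin{equation}\label{eq:upper}
|\partial_t^j\dot z_n|+|\Lambda_{n,j}(h)|\lesssim\|h\|_{H^{2j}}.
\end{equation}
Recall from \eqref{eq:base} that $\partial_x\alpha_n=0$ and $R(x_n)S_ne_n=e_n$ at $(T_*,x_n)$. Thus
\begin{equation}\label{eq:zero}
\Lambda_{n,0}(h)=-\Phi_n(\dot K(T_*)e_n).
\end{equation}
For $j\ge1$, the only term of $\Lambda_{n,j}$ that is not $O(\|h\|_{H^{2j-1}})$ is the one in which all $j$ derivatives fall on $\dot K$. It equals $-\Phi_n(\partial_t^j\dot K(T_*)e_n)$. We now insert \eqref{eq:Kj}. By \eqref{eq:psidot}, each resulting term is $O(\|h\|_{H^{2j-1}})$, except the one containing $\Phi_n(\dot\psi_{2j-1})\ip{e_n}\psi$. We conclude that
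\begin{equation}\label{eq:leading}
\Lambda_{n,j}(h)=-\frac{(-i)^{j-1}}{\sqrt{2\pi}}\Phi_n(D^{2j-1}E_*h)+O(\|h\|_{H^{2j-1}}),\qquad j\ge1.
\end{equation}

\textbf{Step 2.} For $j\ge1$ and $\omega\in\C$, take
\[
h=\omega E_*^{-1}D^{1-2j}g_{m,\xi}.
\]
Then $\|h\|_{H^{2j-1}}\lesssim\xi^{-1/2}$. By \eqref{eq:upper}, \eqref{eq:leading}, and Lemma~\ref{lem:Phi}, as $\xi\to\infty$,
\begin{equation}\label{eq:testj}
\Lambda_{n,j}(h)\to-\frac{(-i)^{j-1}s_n}{\sqrt{2\pi}}\,\omega\,\delta_{mn},\qquad\Lambda_{n,l}(h)\to0\ \ (l<j),\qquad\dot M\to0.
\end{equation}

\textbf{Step 3.} The functional $\Lambda_{n,0}$ needs a different argument. Let $e=E_*^{-1}e_n\in\calD$, so that $(X+2T_*\calL-x_n)e=0$ and $\ip e{u_*}=\sqrt{2\pi}$. Mark the quantities attached to $u_*+\epsilon h$ at time $T_*$ by a subscript $\epsilon$. By \eqref{eq:conj},
\[
(A-x_n)E_\epsilon e+(K_\epsilon-K)E_\epsilon e=2T_*E_\epsilon(\calL_\epsilon-\calL)e.
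\]
Apply $\Phi_n$, which annihilates the first term. Divide by $\epsilon$ and let $\epsilon\to0$. With \eqref{eq:zero} and \eqref{eq:Ldot}, we obtain
\begin{equation}\label{eq:Lambda0}
\Lambda_{n,0}(h)=2T_*\,\Phi_nE_*\big(h\Pi(\bar u_*e)+u_*\Pi(\bar he)\big).
\end{equation}

Now take
\[
h=\omega Xk,\qquad k=E_*^{-1}g_{m,\xi}\in\calD.
\]
We have $X\Pi(\bar u_*e)=\frac i{\sqrt{2\pi}}+\rho_1$, where $\rho_1=\Pi(\bar u_*Xe)$. Set also $\rho_2=Xe$. Both $\rho_1$ and $\rho_2$ lie in $H^\infty$, and \eqref{eq:Lambda0} becomes
\[
\Lambda_{n,0}(h)=\frac{2iT_*\omega}{\sqrt{2\pi}}\Phi_n(g_{m,\xi})+2T_*\Phi_n(E_*f),\qquad f=\omega\rho_1k+\bar\omega u_*\Pi(\rho_2\bar k).
\]
Note that $\|k\|\lesssim\xi^{-1/2}$ and $\|f\|_{H^1}\lesssim\xi^{1/2}$.

We claim that $\|\rho k\|=o(\xi^{-1/2})$ for every continuous $\rho$ vanishing at infinity. By uniform approximation, we may assume that $\rho$ has compact support. Let $k'=E_*^{-1}D^{-1}g_{m,\xi}$. Both $D^{-1}g_{m,\xi}$ and $XD^{-1}g_{m,\xi}$ are $O_{L^2}(\xi^{-3/2})$. Hence $k'$, $\calL k'-k$, and
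\[
(X+2T_*\calL)k'=E_*^{-1}AD^{-1}g_{m,\xi}
\]
are all $O_{L^2}(\xi^{-3/2})$. So $2T_*k=-Xk'+O_{L^2}(\xi^{-3/2})$ and $\|\rho k\|\lesssim\xi^{-3/2}$, which proves the claim.

It follows that $\|f\|=o(\xi^{-1/2})$, and Lemma~\ref{lem:Phi}(2) gives $\Phi_n(E_*f)\to0$. In addition,
\[
\ip{Xk}{u_*}=\ip{Ag_{m,\xi}}{\psi(T_*)}-2T_*\ip{g_{m,\xi}}{\psi_1(T_*)}\to0.
\]
Therefore
\begin{equation}\label{eq:test0}
\Lambda_{n,0}(h)\to\frac{2iT_*s_n}{\sqrt{2\pi}}\,\omega\,\delta_{mn},\qquad\dot M\to0.
\end{equation}

\textbf{Step 4.} If the differential is not onto, there is a nontrivial relation
\[
\mathsf b\,\dot M+\sum_{n,j}\Re\big(\mathsf b_{n,j}\Lambda_{n,j}(h)\big)=0\qquad\text{for all }h,
\]
with $\mathsf b\in\R$ and $\mathsf b_{n,j}\in\C$. Suppose that $\mathsf b_{m,j}\ne0$ for some $m$ and $j$, and take $j$ maximal. Using \eqref{eq:testj} or \eqref{eq:test0} with $\omega=1$ and $\omega=i$, we get $\mathsf b_{m,j}=0$, a contradiction. So all $\mathsf b_{n,j}$ vanish, and $h=u_*$ gives $\mathsf b=0$.

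If $u_*$ is chiral, then $u_*\Pi\bar u_*$ is self-adjoint with range in $\Pi L^2$. Hence $\calL$ and $E_*$ commute with $\Pi$. Also, $X$ maps $\calD\cap H^\infty_+$ into $H^\infty_+$. So all the directions $h$ used above are chiral.
\end{proof}

\section{Construction of blow-up solutions}\label{sec:construct}

In this section, we prove Proposition~\ref{prop:exist}. We prescribe, at the blow-up time, operators satisfying the commutation relation \eqref{eq:conj}. Their finite-dimensional block is the Lax matrix of the classical Calogero--Moser system, and the rank-one commutator condition is the one of \cite{KKS}.

Fix $x_1<\dots<x_N$. Choose $w\in H^\infty$ with $M(w)=m-2\pi N$ which vanishes at each $x_n$ to order exactly $2L_n-1$. Define
\[
\varphi_n=-\frac i{\sqrt{2\pi}}\frac w{X-x_n}\in\calD,\qquad Z_{nl}=\frac{-i}{x_n-x_l}\ \ (n\ne l),\qquad Z_{nn}=0.
\]
We regard $\varphi=(\varphi_1,\dots,\varphi_N)$ as a map $\C^N\to L^2$. On $\mathfrak H=L^2\oplus\C^N$, set
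\[
\mathbb X=\begin{pmatrix}X&0\\0&\diag(x_n)\end{pmatrix},\qquad\bbL=\begin{pmatrix}\calL_w&\varphi\\\varphi^*&Z\end{pmatrix},\qquad\Psi=\begin{pmatrix}w\\\sqrt{2\pi}\,\mathbf 1\end{pmatrix},
\]
where $\mathbf 1=(1,\dots,1)$. The operator $\mathbb X+2t\bbL$ is essentially self-adjoint on $\calD\oplus\C^N$, since it is a bounded perturbation of $(X+2tD)\oplus0$. Let $\bbA(t)$ be its closure. A computation of the four blocks, using \eqref{eq:comm}, gives
\begin{equation}\label{eq:CMrel}
[\bbA(t),\bbL]=i-\frac i{2\pi}\Psi\otimes\Psi\qquad\text{on }\calD\oplus\C^N.
\end{equation}

For small $|t|$, let $w(t)$ be the solution with initial datum $w$, and let $U(t)=W(t)E(t)$ be formed from this solution. By Lemma~\ref{lem:conj}, \eqref{eq:W}, and \eqref{eq:B}, we have $U(X+2t\calL_w)U^*=X$, $Uw=w(t)$, and $\partial_tU=\calP_{w(t)}U$. Put $\varphi_n(t)=U(t)\varphi_n\in\calD$. Conjugation by $U(t)\oplus1$ transforms $\bbA(t)$ and $\Psi$ into
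\begin{equation}\label{eq:block}
\begin{pmatrix}X&b\\b^*&\diag(x_n)+2tZ\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}w(t)\\\sqrt{2\pi}\,\mathbf 1\end{pmatrix},\qquad b=2t\varphi(t).
\end{equation}

\begin{lem}[Spectral density]\label{lem:density}
For small $t\ne0$, the spectral measure of $\Psi$ for $\bbA(t)$ has a bounded continuous density $\rho_t$. For any fixed small $d>0$ and as $t\to0$,
\[
\sup_{|x-x_n|\le d}\rho_t(x)\sim|t|^{-2L_n},\qquad\rho_t(x)\to|w(x)|^2\quad(x\notin\{x_1,\dots,x_N\}).
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} We first expand $\varphi_l(t,x)$ near $(0,x_n)$. Both $w(t)$ and $\varphi_l(t)$ solve equations of the form
\[
\partial_tf=i\partial_{xx}f+V\,w(t,x)
\]
with smooth $V$. By induction on $j$, we have $\partial_t^j\partial_x^kw(0,x_n)=0$ for $2j+k<2L_n-1$. It then follows that
\[
\partial_t^j\partial_x^k\varphi_l(0,x_n)=i^j\partial_x^{2j+k}\varphi_l(0,x_n)\qquad\text{for }2j+k\le2L_n.
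\]
At $t=0$, the function $\varphi_n$ vanishes at $x_n$ to order exactly $2L_n-2$, and $\varphi_l$ vanishes there to order $2L_n-1$ for $l\ne n$. Hence, for any fixed $C_0$ and $|x-x_n|\le C_0|t|$, Taylor's formula gives
\begin{equation}\label{eq:Taylor}
\varphi_l(t,x)=\delta_{ln}C_nt^{L_n-1}+O(|t|^{L_n}),\qquad C_n\ne0.
\end{equation}

\textbf{Step 2.} We use the model \eqref{eq:block}. For $\Im z>0$, the resolvent at $z$ maps $\Psi$ to $(R(z)(w(t)-bp(z)),\,p(z))$, where
\begin{gather*}
p(z)=G(z)^{-1}\big(\sqrt{2\pi}\,\mathbf 1-b^*R(z)w(t)\big),\\
G(z)=\diag(x_n)+2tZ-z-b^*R(z)b.
\end{gather*}
The imaginary part of $\ip{(\bbA(t)-z)^{-1}\Psi}\Psi$ equals $\Im z$ times the squared norm of this vector. If $G(x)$ is invertible for all real $x$, Stieltjes inversion therefore shows that the spectral measure has the density
\begin{equation}\label{eq:rho}
\rho_t(x)=|w(t,x)-b(x)p(x)|^2.
\end{equation}

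We have $G(x)=\diag(x_n-x)+O(t)$ and $b=O(t)$, uniformly in $x$. Take $C_0$ large. If $|x-x_n|\ge C_0|t|$ for all $n$, then $\|G(x)^{-1}\|\lesssim(\min_n|x-x_n|)^{-1}$. In this region, the right side of \eqref{eq:rho} is bounded and has the claimed pointwise limit.

Suppose that $|x-x_n|\le C_0|t|$. The block of $G$ without the index $n$ has a bounded inverse. Let $\mathbf e_n$ be the $n$-th coordinate vector. There is a unique vector $\mathbf v=\mathbf e_n+O(t)$ with $\mathbf v_n=1$ such that $G\mathbf v=\mathsf g\,\mathbf e_n$ for a scalar $\mathsf g$. We have $\mathsf g=\ip{G\mathbf v}{\mathbf v}$, so \eqref{eq:Im} and \eqref{eq:Taylor} give
\[
\Re\mathsf g=x_n-x+O(t),\qquad\Im\mathsf g=-\pi|b(x)\mathbf v|^2,\qquad|b(x)\mathbf v|\sim|t|^{L_n}.
\]
In particular $\mathsf g\ne0$, and $G(x)$ is invertible. Block inversion yields
\[
p(x)=\frac{\sqrt{2\pi}+O(t)}{\mathsf g}\,\mathbf v+O(1),\qquad\sqrt{\rho_t(x)}=\big(\sqrt{2\pi}+O(t)\big)\frac{|b(x)\mathbf v|}{|\mathsf g|}+O(1).
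\]
The last expression is $O(|t|^{-L_n})$. It is comparable to $|t|^{-L_n}$ at a zero of $\Re\mathsf g$. Such a zero exists, because $\Re\mathsf g$ has opposite signs at $x=x_n\pm C_0|t|$.
\end{proof}

\begin{lem}[Reconstruction]\label{lem:SvN}
For small $t\ne0$, there exist $u\in H^\infty$ and a unitary map $\mathfrak H\to L^2$ which transforms $(\bbA(t),\bbL,\Psi)$ into $(X,\calL_u,u)$.
\end{lem}

\begin{proof}
Write $\bbA=\bbA(t)$. In the model \eqref{eq:block}, $\bbA$ differs from $X\oplus0$ by a finite rank operator with range in $\calD\oplus\C^N$. Hence $e^{is\bbA}$ is a strongly continuous group on $\calD\oplus\C^N$. This space is a core for $\bbL$. So we can integrate \eqref{eq:CMrel} and obtain
\[
e^{-is\bbA}\bbL e^{is\bbA}=\bbL+s-\frac1{2\pi}\int_0^se^{-i\sigma\bbA}\Psi\otimes e^{-i\sigma\bbA}\Psi\,d\sigma.
\]
By Plancherel's theorem, $\int_\R|\ip f{e^{i\sigma\bbA}\Psi}|^2d\sigma\le2\pi\|\rho_t\|_{L^\infty}\|f\|^2$. Thus
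\[
\Gamma=\frac1{2\pi}\int_0^\infty e^{i\sigma\bbA}\Psi\otimes e^{i\sigma\bbA}\Psi\,d\sigma
\]
is bounded. The self-adjoint operator $\mathbb D=\bbL+\Gamma$ satisfies the Weyl relation $e^{-is\bbA}\mathbb De^{is\bbA}=\mathbb D+s$.

By the Stone--von Neumann theorem \cite[Theorem VIII.14]{RS}, the pair $(\bbA,\mathbb D)$ is unitarily equivalent to a direct sum of copies of $(X,D)$. By the Kato--Rosenblum theorem \cite[Theorem XI.8]{RS}, a finite rank perturbation does not change the absolutely continuous part up to unitary equivalence. So there is exactly one copy.

Let $u$ be the image of $\Psi$. Then $|u|^2=\rho_t$ is bounded, and \eqref{eq:integral} shows that $\bbL$ is transformed into $\calL_u$. Since $\bbL$ preserves $H^\infty\oplus\C^N$, we have $u\in\operatorname{Dom}(\calL_u^k)$ for all $k$. Hence $u\in H^1$, and then $u\in H^\infty$ by induction using \eqref{eq:domain}.
\end{proof}

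\begin{proof}[Proof of Proposition~\ref{prop:exist}]
\textbf{Step 1.} Fix a small $T>0$, and let $u_0$ be given by Lemma~\ref{lem:SvN} at $t=-T$. Its mass is $\|\Psi\|^2=m$. The unitary map of that lemma sends $H^\infty\oplus\C^N$ into $\bigcap_k\operatorname{Dom}(\calL_{u_0}^k)=H^\infty$. So it sends the core $\calD\oplus\C^N$ into $\calD$. It therefore transforms $\bbA(t-T)$ into the closure of $X+2t\calL_{u_0}$, for every $t$.

By Lemma~\ref{lem:SvN}, $\bbA(t-T)$ has no eigenvalue for $0\le t<T$. The eigenvalues of $\bbA(0)=\mathbb X$ are $x_1,\dots,x_N$. Lemma~\ref{lem:conj} and Proposition~\ref{prop:formula} now give
\[
T(u_0)=T,\qquad|u(t,x)|^2=\rho_{t-T}(x).
\]
By Lemma~\ref{lem:density} and Proposition~\ref{prop:decomp}(3), we have $|a_n(t,u_0)|\sim(T-t)^{L_n}$. So $u_0$ has type $\bfL$ by \eqref{eq:criterion}. Lemma~\ref{lem:density} also gives $|u^*|=|w|$. Thus the smooth function $u^*$ vanishes at $x_n$ to order exactly $2L_n-1$.

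\textbf{Step 2.} Let $N=1$ and $x_1=0$, and choose $w$ with $\calG(w)$ odd. Denote the reflection by $\mathsf R$. For any $u\in H^\infty$, multiplication by $\exp(-\frac i2\int_{-\infty}^x|u|^2)$ transforms $(X,\calL_u,u)$ into $(X,\widetilde\calL_v,v)$, where
\[
v=\calG(u),\qquad\widetilde\calL_v=D-\tfrac12v\,\sgn(D)\,\bar v,\qquad\mathsf R\widetilde\calL_v\mathsf R=-\widetilde\calL_{\mathsf Rv}.
\]
In this gauge for $w$, the function $w$ is odd and $\varphi_1$ is even. Hence $(-\mathsf R)\oplus1$ anticommutes with $\mathbb X$ and $\bbL$ and fixes $\Psi$.

Let $v_0=\calG(u_0)$. Transporting this symmetry, we obtain a unitary operator $\calJ$ on $L^2$ which anticommutes with $X$ and $\widetilde\calL_{v_0}$ and fixes $v_0$. Since $\calJ\mathsf R$ commutes with $X$, we have $\calJ=\mu\mathsf R$ for a unimodular function $\mu$. From $v_0=\mu\mathsf Rv_0$, it follows that $\calJ$ anticommutes with $v_0\sgn(D)\bar v_0$, and hence with $D$. So $\mu$ is constant, and $v_0$ is even or odd.

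If $v_0$ were odd, the solution of \eqref{GCM} would remain odd. Then \eqref{eq:gauged} would give $\|Q_{a,z}+Q_{a,-z}\|\to0$, which is impossible because $Q>0$. Therefore $u_0\in H^\infty_\rad$.
\end{proof}

\end{document}
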